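\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\RM}{{\mathbb R}}
\newcommand{\TM}{{\mathbb T}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Gen}{{\bf A}}
\newcommand{\Sum}{{\bf S}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Hh}{{\cal H}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Ww}{{\cal W}}
\newcommand{\one}{{\bf 1}}
\newcommand{\HS}{{\rm HS}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\Qed}{\hfill$\Box$\vspace{.2cm}}

\begin{document}

\title{Absolutely continuous spectrum for sparse potentials\\ and quantum percolation with slowly decaying density}
\author{Claude}
\date{Autonomous unpublished manuscript}
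\maketitle

\begin{abstract}
Impurities of arbitrary strength are placed independently on $\ZM^d$, $d\geq 2$, with a density decaying as $|x|^{-\alpha}$. It is proved that for every $0<\alpha<1$ the absolutely continuous spectrum almost surely covers the free band with infinite multiplicity. In this range a particle collides infinitely often, and the scattering methods available for sparse potentials do not apply. Vacancies are allowed, so that the result covers quantum site percolation with decaying vacancy density. The proof reveals the impurities successively, replaces the unknown ones by their average $t$-matrix, and controls an effective resistance in the network formed by the squared resolvent entries.
\end{abstract}

\section{Introduction}

A crystal can be almost clean in two ways. Either every site is perturbed a little, or a few sites are perturbed strongly. The second situation is that of dilute alloys and of quantum percolation \cite{GLM,KE}. In both cases one expects extended states in dimension $d\geq 3$. A standard way to approach such questions, which is also meaningful for $d=2$, is to let the disorder fade out at infinity and to ask how slowly it may do so without destroying the absolutely continuous spectrum. For strong impurities this leads to the sparse random potentials studied in \cite{Mol,MV,HK}.

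Let $\Delta$ be the adjacency operator of $\ZM^d$, $d\geq 2$. Each site $x$ independently carries an impurity with probability $\min\{1,\lambda|x|^{-\alpha}\}$, where $\lambda>0$. The strengths $w_x$ of the impurities are independent with a common law $\rho\neq\delta_0$ on the circle $\RM\cup\{\infty\}$. The Hamiltonian is
\begin{equation}\label{eq-H}
H\;=\;\Delta+\sum_{x\ {\rm impurity}}w_x\,|x\rangle\langle x|\;,
\end{equation}
where $w_x=\infty$ means that $x$ is deleted from the lattice. We suppose that the support $\Ww$ of $\rho$ is either a compact subset of $\RM$ or countable. No smallness or centering is required. The case $\rho=\delta_\infty$ is site percolation. Our result, Theorem~\ref{theo-ac} below, is that for all $0<\alpha<1$ and almost surely
\begin{equation}\label{eq-result}
[-2d,2d]\;\subset\;\sigma_{\rm ac}(H)\;,
\end{equation}
with infinite multiplicity at almost every energy of this interval. For site percolation this says that the absolutely continuous part of $H$ is unitarily equivalent to $\Delta$.

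Earlier proofs of \eqref{eq-result} for sparse potentials compare $H$ with $\Delta$ through wave operators or convergent multiple scattering expansions \cite{Kri,Mol,MV,HK,JP}; see \cite{DK} for a survey of decaying potentials. To our knowledge none of them reaches $\alpha<1$. Indeed, the mean free path at $x$ is of order $|x|^\alpha$. For $\alpha<1$ it is much shorter than $|x|$, so that the particle has to diffuse to infinity. The same threshold, a variance decaying as $|x|^{-1}$, appears in Bourgain's theorem on potentials of decaying amplitude \cite{Bou}. In dimension two, \eqref{eq-result} is not expected to hold for $\alpha=0$ (localization for the uniform single-site law is the subject of \cite{OA2}), so the condition $\alpha>0$ should be optimal there.

For weak potentials the diffusive regime has recently become accessible. Black, Drogin and Hern\'andez \cite{BDH} use the fourth moments of the rows of the resolvent, and finite-volume delocalization is studied in \cite{DBU}. Closest to this work is the preprint \cite{OA1} on absolutely continuous spectrum for small uniformly distributed potentials in $d\geq 3$. There an artificial damping is traded step by step for true randomness, while one monitors the Laplacian given by the Ward identity, its inverse form, the fourth moments and the entrywise square of the resolvent. We use the same scheme and the same objects. In physical terms the damped sites are B\"uttiker's voltage probes \cite{But}, and the damping is the average $t$-matrix of Foldy \cite{Fol}. For quantum percolation on trees we refer to \cite{Bor,BO}.

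The steps in \cite{OA1} start from the smallness of the potential. Here each impurity changes the resolvent nearby by a quantity of order one, and for small $\alpha$ there are infinitely many large clusters of impurities. Three ingredients deal with this. Whenever an impurity is found, a whole cube around it is revealed at once. The $T$-matrices of clusters are bounded uniformly by a compactness argument. Finally, a particular effective resistance is shown to be a supermartingale up to small errors, in spite of these large steps (Proposition~\ref{prop-Z}).

Let us also say what is not proved. The borderline value $\alpha=1$ is not treated, and singular spectrum inside the band is not excluded. The latter does occur: for site percolation with $\alpha\leq\frac12$ there are infinitely many isolated sites. No result of the preprints just mentioned is used in the proofs.

\section{The resistor network of a damped resolvent}
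\label{sec-network}

Call $E\in(-2d,2d)\setminus2\ZM$ {\it regular} if it is not an eigenvalue of any operator \eqref{eq-H} with finitely many impurities and strengths in $\Ww$. All but countably many energies of the band are regular. This is clear if $\Ww$ is countable. If $\Ww\subset\RM$, it holds because a finitely supported real potential creates no eigenvalue in $(-2d,2d)$ \cite{IM}.

We fix a regular $E$ and a finite set $\Lambda\subset\ZM^d$, and put $z=E+\imath\eta$ with $0<\eta\leq\eta_0$ and $\eta_0$ small. Let $G^0=(\Delta-z)^{-1}$ and $m=G^0_{00}$. The constants $c,C$ and those implicit in $\lesssim$, $\asymp$ and $\Oo$ depend on $d,\alpha,\lambda,\rho,E,\Lambda$, but never on $\eta$. Distances and balls refer to the maximum norm $|\cdot|_\infty$.

Let $O\subset\ZM^d$ be a set of sites called {\it open}. Let $W$ be a potential which is bounded on $O$ with $\Im W_x=-\Gamma_x<0$, and which is real or infinite on the other, {\it closed}, sites. Set
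$$
G=(\Delta+W-z)^{-1}\;,\qquad T_{xy}=|G_{xy}|^2\;,\qquad I_x=\Im G_{xx}\;,
$$
with $G$ extended by zero to deleted sites. The matrix $G$ is symmetric.

Let $\Omega$ be the disjoint union of $O$ and a copy of $\ZM^d$, called the ground. It carries the weights $\gamma=\Gamma$ on $O$ and $\gamma=\eta$ on the ground. Norms and scalar products without index are those of $\Hh=\ell^2(\Omega,\gamma)$. Functions on $O$ are extended by zero to the ground and also act as multiplication operators. A kernel such as $G$ acts on $\Hh$ by $(Gf)_a=\sum_{a'\in\Omega}G_{aa'}\gamma_{a'}f_{a'}$. For any site $x$ let $g_x=(G_{ax})_{a\in\Omega}\in\Hh$. The Ward identity reads
\begin{equation}\label{eq-Ward}
\langle g_x,g_y\rangle\;=\;\Im G_{xy}\;.
\end{equation}
It gives $\|Gf\|^2=\Im\langle f,Gf\rangle$. Hence, for every Hilbert--Schmidt operator $B$,
\begin{equation}\label{eq-Bessel}
\|G\|_{\Hh\to\Hh}\leq 1\;,\qquad \sum_{u\in O}\Gamma_u\|Bg_u\|^2\leq\|B\|_\HS^2\;.
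\end{equation}

For real functions $f$ on $O$ we introduce
$$
\mu_x(f)=\langle g_x,fg_x\rangle=\sum_{y\in O}T_{xy}\Gamma_yf_y\;,\qquad (Pf)_x=\frac{\mu_x(f)}{I_x}\;,
$$
$$
\Ee(f)=\frac12\,\|[f,G]\|_\HS^2=\frac12\sum_{a,a'\in\Omega}\gamma_a\gamma_{a'}T_{aa'}(f_a-f_{a'})^2\;.
$$
By \eqref{eq-Ward}, $P$ is a substochastic kernel on $O$ which is reversible for the weights $\Gamma_xI_x$, and $\Ee(f)=\sum_x\Gamma_xI_xf_x(f-Pf)_x$ is its Dirichlet form. The norm dual to $\Ee^{1/2}$ is denoted by $\|\cdot\|_*$. Finally let
$$
T^{(2)}_{xy}=\sum_{u\in O}T_{xu}\Gamma_uT_{uy}\;,\qquad q_x=T^{(2)}_{xx}\;,\qquad
\nu_x(f)=\sum_{y\in O}T^{(2)}_{xy}\Gamma_yf_y\;,\qquad Z_x=\|\nu_x\|_*^2\;.
$$
Thus $Z_x$ is essentially the resistance to the ground seen from two steps away from $x$.

\begin{proposi}\label{prop-net}
Suppose $I_y\asymp1$ on $O$. Then $\eta\|f\|^2\lesssim\Ee(f)\lesssim\|f\|^2$ and $\|f-Pf\|^2\lesssim\Ee(f)$. For $x\in O$,
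$$
\sum_{y\in O}\Gamma_y\bigl(T^{(2)}_{xy}\bigr)^2\;\lesssim\;Z_x\;\lesssim\;\|\mu_x\|_*^2\;\lesssim\;q_x+Z_x\;.
$$
\end{proposi}

\Proof The lower bound on $\Ee$ comes from the edges joining each $y\in O$ to its copy in the ground. The next two bounds and $\Ee(Pf)\leq\Ee(f)$ follow from $-1\leq P\leq1$. Testing $\nu_x$ with $f=T^{(2)}_{x\,\cdot}$ gives the first displayed inequality. As $\Ee(|f|)\leq\Ee(f)$, the other two need only be tested with $f\geq0$. Then $\nu_x(f)\asymp\mu_x(Pf)$ and $|\mu_x(f-Pf)|\leq q_x^{1/2}\|f-Pf\|$. \Qed

\section{The revealing process}
\label{sec-process}

Choose a large radius $r_0=2^{j_0}$ and put $r_x=\max\{|x|_\infty,r_0\}$. The process runs through stages $j=j_0,j_0+1,\ldots$ Stage $j$ treats the shell $A_j=\{2^j\leq r_x<2^{j+1}\}$, and during this stage we write
$$
r=2^j\;,\qquad R=r^{\alpha/(100d)}\;.
$$
Let $\widetilde H$ be the operator \eqref{eq-H} with impurity probabilities $\widetilde p_x=\lambda\max\{|x|,r_0\}^{-\alpha}$, except that the central cube $|x|_\infty\leq2r_0^{\alpha/(100d)}$ is kept empty. It can be coupled to $H$ so that the potentials differ at finitely many sites only.

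For $\Im g>0$ the $t$-matrix $t(w,g)=w/(1+wg)$ satisfies $|t|\leq1/\Im g$ and $\Im t=-|t|^2\Im g$. Let $\tau_k=\int t(w,m)^k\rho(dw)$ for $k=1,2$. A closed site carries its true potential in $\widetilde H$. An open site carries
\begin{equation}\label{eq-W}
W_x=\tau_1p_x\;,\qquad\mbox{so that}\qquad\Gamma_x=p_x\,\Im m\int|t(w,m)|^2\rho(dw)\asymp p_x\;.
\end{equation}
At time zero all sites are open and $p_x=\widetilde p_x$. Later $p_x$ is the conditional probability of an impurity at $x$. A {\it move} closes a finite set $N\subset O$, and the set of impurities in $N$ is denoted by $C_N$. There are three kinds of moves.

\vspace{.1cm}

\noindent(M1) At time zero the central cube is closed.

\vspace{.1cm}

\noindent(M2) Stage $j$ lasts for a time $(2d+2)\log r$. Each impurity on an open site of $A_j$ announces itself after an independent exponential time of mean one. Thus a site $u\in O\cap A_j$ is announced at rate $p_u$, and $\dot p_u=-p_u(1-p_u)$ as long as it stays open. Upon an announcement, we inspect growing cubes centered at $u$. We stop at the first cube $B$ such that all impurities in $O\cap B$ are at distance more than $R$ from the complement of $B$, and every cube of an earlier move (M1) or (M2) lies inside $B$ or at distance at least $3$ from $B$. Then $N=O\cap B$.

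\vspace{.1cm}

\noindent(M3) At the end of stage $j$ the rest of $A_j$ is closed.

\vspace{.1cm}

Given the history, the open sites remain independent. Note that $p_x\lesssim r^{-\alpha}$ on $O$, and that $p_u\lesssim p_x$ for $u\in O\cap A_j$ and $x\in O\cap(A_j\cup A_{j+1})$.

Fix an integer $K\geq2d/\alpha$. The process is aborted in three cases: an inspection finds more than $K$ new impurities, a move (M3) finds an impurity, or after a move some ball of radius $r_x^{\alpha/(20d)}$ around a site $x$ contains more than $K$ revealed impurities. In the first two cases the move is not carried out.

\begin{proposi}\label{prop-geo}
The probability that the process is ever aborted tends to $0$ as $r_0\to\infty$. For a suitable constant $C$, let $U_u$ be the set of open sites within distance $CR$ of $u$. In a move {\rm (M2)} at $u$, every site of $N$ is joined to $u$ by a nearest neighbor path in $U_u$.
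\end{proposi}

\Proof A new impurity rules out at most $R+1$ radii. An earlier cube rules out at most its diameter plus $5$ radii, and if it rules out a radius that is tried, it ends up inside $B$. At most $K+1$ earlier cubes are centered within distance $R^2$ of $u$. Induction on the number of nested cubes therefore shows that all inspected cubes have radius $\Oo(R)$.

The closed set consists of the large cube formed by the completed shells and of small cubes, the maximal ones being at mutual distance at least $3$. Take a path of length $\Oo(R)$ outside the large cube and lead it around each small cube along the adjacent layer of sites. This is possible since the part of such a layer outside the large cube is connected.

The probability that one of the above balls contains more than $K$ impurities is at most $C\sum_xr_x^{-19\alpha(K+1)/20}$, which tends to $0$. This also covers the first case of abortion. The second has probability $\Oo(r^{-2})$ in each stage. \Qed

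\section{Resolvent far from the revealed region}

A site is {\it touched} if it is closed or if $p_x\neq\widetilde p_x$. An untouched site $x$ is {\it remote} if all touched sites $y$ satisfy $|y|_\infty\leq\frac35|x|_\infty$. At time zero all sites are remote. The shell $A_{j+1}$ is remote at the beginning of stage $j$, and the later shells are remote throughout this stage. Let $Q$ be the operator on the unweighted space $\ell^2(O)$ with entries
$$
Q_{xy}=\Gamma_x^{1/2}\,(G_{xy})^2\,\Gamma_y^{1/2}\;.
$$

\begin{proposi}\label{prop-remote}
There is $c_1>0$ such that the following holds for large $r_0$.

\noindent{\rm(i)} If $x$ is remote, then $I_x\asymp1$ and $|G_{xy}-G^0_{xy}|\lesssim r_x^{-c_1}(1+I_y^{1/2})$ for every site $y$.

\noindent{\rm(ii)} If $A_k$ is remote and $I_y\lesssim1$ on $O$, then $\|\one_{A_k}Q\|\lesssim2^{-c_1k}$.

\noindent{\rm(iii)} If $I_y\asymp1$ and $\|\mu_y\|_*\lesssim1$ for all open $y$ that are not remote, then $\|\mu_x\|_*\lesssim r_x^{-c_1}$ for all remote $x$.
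\end{proposi}

\Proof (i) Put $\ell=r_x^\alpha$ and let $\delta>0$ be small, in particular $\alpha\delta\leq(1-\alpha)/2$. We only use that the sites within distance $C\ell^{1+\delta}$ of $x$ are untouched. Let $x_0$ be any of them and $\zeta=z-W_{x_0}$, so that $\Im\zeta=\eta+\Gamma_{x_0}\gtrsim\ell^{-1}$. Let $\psi_x$ be the free Green function $G^\zeta(\cdot-x)$ of Appendix~A, restricted to the ball $B_x$ of radius $\ell^{1+\delta}$ around $x$. Then $(\Delta+W-z)\psi_x=\delta_x+\Gamma f$, where $\Gamma f$ is the sum of $(W-W_{x_0})\psi_x$ and a boundary term smaller than any power of $r_x$. On $B_x$ one has $|W-W_{x_0}|\lesssim\Gamma\ell^{1+\delta}/r_x$. Since $\Im\zeta\sum_y|G^\zeta(y)|^2=\Im G^\zeta(0)$, it follows that $\|f\|\lesssim r_x^{-(1-\alpha)/2}$. As $g_x=\psi_x-Gf$,
\begin{equation}\label{eq-param}
\|g_x-\psi_x\|\lesssim r_x^{-(1-\alpha)/2}\;,\qquad|G_{xy}-\psi_x(y)|\lesssim r_x^{-(1-\alpha)/2}I_y^{1/2}\;.
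\end{equation}
Now (i) follows from \eqref{eq-Ward} and Lemma~\ref{lem-free}(i).

(ii) Cut $A_k$ into cubes of side $\ell^{1+\delta}$ and use one $x_0$ for each cube. By \eqref{eq-param} and the Schur test with weights $\Gamma^{1/2}$, replacing $Q_{xy}$ by $\Gamma_{x_0}\psi_x(y)^2$ costs $\Oo(2^{-ck})$. Up to a negligible tail, the rows of one cube then belong to a convolution operator of norm $\Oo(\ell^{-c})$, by Lemma~\ref{lem-free}(iii). The supports of the rows of different cubes have bounded overlap.

(iii) Consider the region $|y|_\infty\geq\frac23|x|_\infty$, or all of $\ZM^d$ if no site is touched. For $r'=r_x,2r_x,4r_x,\ldots$ let $D$ be its part where $r'/2\leq r_y\leq2r'$, and let now $\ell=(r')^\alpha$. The estimates \eqref{eq-param} hold for all sites in and near $D$. We claim that
\begin{equation}\label{eq-Poincare}
\Ee(f)\;\gtrsim\;\ell^{-1-d(1+\delta)}\sum_{y,y'\in D,\ |y-y'|_\infty\leq\ell^{1-\delta}}(f_y-f_{y'})^2\;.
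\end{equation}
If $\eta\geq\ell^{-1-\delta}$, then by \eqref{eq-param} the ground carries a part $\gtrsim\ell^{-\delta}$ of $\|g_y\|^2$. So $\Ee(f)\gtrsim\ell^{-1-\delta}\sum_Df_y^2$, which implies \eqref{eq-Poincare}.

Otherwise the rows of $P$ near a site $x_0\in D$ agree, up to $o(1)$ in $\ell^1$, with translates of $a(y)=\Gamma_{x_0}|G^\zeta(y)|^2/\Im G^\zeta(0)$. This kernel has mass $1-o(1)$, and $|\hat a(\xi)|\lesssim\min\{1,(\ell|\xi|)^{-c}\}$ by Lemma~\ref{lem-free}(ii). For a large fixed $k$, Plancherel's identity gives $\|a^{*k}-a^{*k}(\cdot-v)\|_{\ell^2}\lesssim|v|\,\ell^{-1-d/2}$. The mass of $a^{*k}$ beyond distance $\ell\log^2\ell$ is $o(1)$. Thus the same difference is $o(1)$ in $\ell^1$ when $|v|_\infty\leq\ell^{1-\delta}$. For $y,y'$ as in \eqref{eq-Poincare}, the measures $P^k(y,\cdot)$ and $P^k(y',\cdot)$ therefore have common mass at least $\frac12$ in a ball of radius $C\ell^{1+\delta}$. Reversibility and the Cauchy--Schwarz inequality give $P^{2k}(y,y')\gtrsim\ell^{-d(1+\delta)}$. As $1-P^{2k}\leq2k(1-P)$, this proves \eqref{eq-Poincare}.

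Let $f$ be finitely supported with $\Ee(f)\leq1$. Tile $D$ by cubes of side $c\ell^{1-\delta}$ and let $\bar f$ be the average of $f$ on each cube. For $\delta\leq1/(6d)$, \eqref{eq-Poincare} yields
$$
\|\one_D(f-\bar f)\|^2\lesssim\ell^{2d\delta}\;,\qquad\sum_{\mbox{\scriptsize adjacent cubes}}(\bar f-\bar f')^2\lesssim\ell^{1-d+3d\delta}\leq\ell^{-1/2}\;.
$$
In the grid of cubes the resistance between any two points is $\Oo(\log r')$ because $d\geq2$. So $\bar f$ oscillates by $\Oo(\ell^{-1/5})$ on $D$. By \eqref{eq-Poincare} the same bound compares overlapping cubes of consecutive scales. Summing over $r'$ gives $|\bar f|\lesssim r_x^{-\alpha/5}$ on $B_x$. Outside $B_x$ we write $f=(f-Pf)+Pf$ and use \eqref{eq-param}. Altogether,
$$
\|\mu_x\|_*\;\lesssim\;q_x^{1/2}r_x^{\alpha d\delta}+r_x^{-\alpha/5}+r_x^{-(1-\alpha)}\sup_{y\in O}\|\mu_y\|_*\;.
$$
By (i) and the decay of $G^0$, $q_x\lesssim r_x^{-c}$ with $c$ independent of $\delta$. We now fix $\delta$ so that the first term is a negative power of $r_x$. The supremum is finite by Proposition~\ref{prop-net}. By the last inequality it is then $\Oo(1)$, and (iii) follows. \Qed

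\section{Perturbative formulas for the resolvent}
\label{sec-resolvent}

In stage $j$ let $\Aa=O\cap(A_j\cup A_{j+1})$ be the set of {\it active} sites. All other open sites are remote. Put $b=r^{-\beta}$, where $0<\beta\leq\alpha/25$ is so small that $r^{-c_1}\leq b^4$ and $|G^0_{xy}|\lesssim b^2$ for $|x-y|_\infty>R$. In particular,
\begin{equation}\label{eq-negl}
r^{-\alpha}R^{10d}\leq b^{20}\;.
\end{equation}
This inequality makes all terms involving two nearby sites negligible. The property to be propagated is the following.

\vspace{.2cm}

\noindent{\bf Condition (H).} {\sl

\noindent{\rm(H1)} $|G_{xy}-G^0_{xy}|\leq b$ for $x\in\Aa\cup\Lambda$, $y\in\Aa$, and $|G_{xy}-G^0_{xy}|\leq1$ for $x,y\in\Lambda$.

\noindent{\rm(H2)} $Z_x\leq b^2$ for $x\in\Aa$.

\noindent{\rm(H3)} $\|\one_\Aa Q\one_\Aa\|\leq b^{1/2}$.}

\vspace{.2cm}

Throughout this section and the next, (H) is assumed. Put $e_u=G_{uu}-m$. Propositions~\ref{prop-net} and \ref{prop-remote} give, in this order and for all $x,y\in O$,
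\begin{equation}\label{eq-facts}
|e_x|\lesssim b\;,\qquad|G_{xy}|\lesssim b+\one_{|x-y|_\infty\leq R}\;,\qquad q_x\lesssim b^2\;,\qquad\|\mu_x\|_*\lesssim b\;.
\end{equation}
After (M1), also $|G_{xy}|\lesssim b$ and $q_x\lesssim b^2$ for $x\in\Lambda$, $y\in O$.

Objects after a move carry a prime, while the norm $\|\cdot\|$ remains the one before the move. Let $\pi_N=\sum_{i\in N}p_i$, and let $|\Tt|$ be the sum of the moduli of the entries of a matrix $\Tt$. We first add the impurities on $C_N$ and then subtract the damping \eqref{eq-W} on $N$. Lemma~\ref{lem-cluster} for the first operation and a Neumann series for the second give
\begin{equation}\label{eq-move}
G'=G-D\;,\qquad D_{xy}=\sum_{i,k\in N}G_{xi}\Tt_{ik}G_{ky}\;,\qquad\Tt=\Tt^1+\Tt^2\;,\qquad|\Tt^1|\lesssim1\;,\quad|\Tt^2|\lesssim\pi_N\;.
\end{equation}
Both matrices are symmetric, and $\Tt^1$ is supported on $C_N\times C_N$. If $C_N=\{u\}$, then $\Tt^1=t(w_u,G_{uu})$. For a function $X\geq0$ on $O$ define
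$$
\theta(X)=\sum_{i\in C_N}X_i+b^{-2}\pi_N\sum_{i\in N}X_i\;,\qquad\vartheta_y=\theta(|G_{y\,\cdot}|)\;.
$$
In all moves $b^{-2}\pi_N|N|\lesssim b^4$. Hence $\theta(1)\lesssim1$ and $\vartheta_y^2\lesssim\theta(T_{y\,\cdot})\lesssim\vartheta_y$ on $O$. As $C_N$ is at distance more than $R$ from $O\setminus N$,
\begin{equation}\label{eq-off}
\vartheta_y\lesssim b\;,\qquad\sum_{i,k}|G_{yi}|\,|\Tt_{ik}|\,X_k\lesssim b\,\theta(X)\qquad\mbox{for }y\in O\setminus N\;.
\end{equation}

From now on $\sum_u$ runs over $O\cap A_j$. For a quantity $F$ depending on a move (M2), let $\Sum F=\sum_up_u\EE_uF$, where $\EE_u$ is the expectation given an announcement at $u$. A move that is not carried out contributes zero. The generator of the process is $\Gen F=\dot F+\Sum(F'-F)$. Given an announcement at $u$, both $\pi_N$ and the probability of finding a further impurity are $\Oo(r^{-\alpha}R^d)$. Each site lies in $\Oo(R^d)$ of the sets $U_u$. So \eqref{eq-negl} implies, for $X$ known before the move,
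\begin{equation}\label{eq-theta}
\Sum\,\theta(X)\lesssim\sum_{i\in O}\Gamma_iX_i\;,\qquad\Sum\,\theta(X)^2\lesssim\|X\|^2\;.
\end{equation}

The choice \eqref{eq-W} makes the decay of the damping cancel the mean jump. Indeed $\dot W_u=-(1-p_u)\tau_1p_u$ and $\int t(w,G_{uu})\rho(dw)=\tau_1-\tau_2e_u+\Oo(b^2)$. Therefore
\begin{equation}\label{eq-mean}
\Gen G_{xy}=-\sum_{i,k}G_{xi}\overline\Tt_{ik}G_{ky}\;,\qquad
\overline\Tt=\sum_up_u\Bigl[\bigl(-\tau_2e_u+\Oo(b^2)\bigr)|u\rangle\langle u|+\Tt^{(u)}\Bigr]\;,
\end{equation}
where $\Tt^{(u)}$ is supported on $U_u\times U_u$ and $|\Tt^{(u)}|\lesssim r^{-\alpha}R^d$. In particular,
\begin{equation}\label{eq-meanbound}
\sum_{i,k}|\overline\Tt_{ik}|X_iY_k\lesssim b\,\|X\|\,\|Y\|\;,
\end{equation}
and $b$ improves to $b^2$ if the term with $e_u$ is left out. Similarly,
\begin{equation}\label{eq-optical}
p_u\int|t(w,G_{uu})|^2\rho(dw)=\frac{\Gamma_u}{I_u}\bigl(1+\Oo(b)\bigr)\;.
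\end{equation}
Below, $\circ$ is the entrywise product of matrices.

\begin{proposi}\label{prop-G}
{\rm(i)} Let $x,y\in\Aa\cup\Lambda$. Then $|D_{xy}|\lesssim b^2$ in the moves {\rm(M1)} and {\rm(M3)}, and in {\rm(M2)} if $x,y\notin N$. Moreover,
$$
\Gen G_{xy}=\tau_2\sum_up_ue_uG_{xu}G_{uy}+\Oo(b^2)\;,\qquad\Sum|D_{xy}|^2\lesssim T^{(2)}_{xy}+b^4\;.
$$
{\rm(ii)} On $\ell^2(\Aa)$, the matrix $Y=\Gamma^{1/2}(G'\circ G'-G\circ G)\Gamma^{1/2}$ satisfies $\|Y\|\lesssim b$ and $\|\Sum\,Y^*Y\|\lesssim b^2$. Furthermore $\|\Gamma^{1/2}\Gen(G\circ G)\Gamma^{1/2}\|\lesssim b$.
\end{proposi}

\Proof Item (i) follows directly from \eqref{eq-negl}--\eqref{eq-move} and \eqref{eq-mean}.

For (ii), let $\widehat G=\Gamma^{1/2}G\Gamma^{1/2}$, which is a contraction on $\ell^2(\Aa)$, and view $g_i$ as a multiplication operator on this space. Separating the rows within distance $R$ of $i$ shows $\|g_i\widehat G\|\lesssim b$. The part of $Y$ linear in $D$ is $-2\sum\Tt_{ik}g_i\widehat Gg_k$. Applied to a unit vector $f$ it has norm $\lesssim b\,\theta(X)$, where $X_k=\|g_kf\|_{\ell^2}$ satisfies $X\lesssim1$ and $\|X\|\lesssim1$. The quadratic part has entries bounded by $C\sum|\Tt_{ik}|v_i(x)v_k(y)$, where $v_i=\Gamma^{1/2}T_{i\,\cdot}$ and $\|v_i\|_{\ell^2}\lesssim b$. It obeys the same bound with $X_k=\sum_yv_k(y)|f_y|$, because $\Gamma^{1/2}T\Gamma^{1/2}$ is bounded by the Schur test. With \eqref{eq-theta} this proves the first two claims.

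In the drift, the linear part is $\Oo(b)$ by \eqref{eq-meanbound}. The quadratic part has entries $\Gamma_x^{1/2}\Gamma_y^{1/2}\tau_2\sum_up_uG_{xu}^2G_{uy}^2$, up to a matrix of norm $\Oo(b)$ by the Schur test. This is a bounded multiple of $Q\one_{A_j}Q$, which is $\Oo(b)$ by (H3). \Qed

\section{Perturbative formula for the resistance}

Condition (H) allows $Z_x$ to be of order $b^2$. The next result shows that it only moves on the smaller scale $b^3$.

\begin{proposi}\label{prop-Z}
Let $x\in\Aa$, and put $Z_x'=Z_x$ if $x\in N$. Then $|Z_x'-Z_x|\lesssim b^3$ in every move, and
$$
\Sum(Z_x'-Z_x)^2\lesssim b^6\;,\qquad\Gen Z_x\leq Cb^3\;.
$$
\end{proposi}

\Proof One has $Z_x=\max_fJ(f)$ with $J(f)=2\nu_x(f)-\Ee(f)$. The maximizer $h$ satisfies $\Ee(h)=Z_x$ and
\begin{equation}\label{eq-h}
I_y(h-Ph)_y=T^{(2)}_{xy}\;.
\end{equation}
By \eqref{eq-facts}, both $T^{(2)}_{xy}$ and $(Ph)_y$ are $\Oo(b^2)$, so $\|h\|_\infty\lesssim b^2$. Completing the square gives, for $x\notin N$,
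\begin{equation}\label{eq-square}
Z_x'-Z_x=J'(h)-J(h)+\|\nu_x'-\Ee'(h,\cdot)\|_{*'}^2\;,
\end{equation}
where the last norm is dual to $(\Ee')^{1/2}$. Put
$$
s_i=\|(h-h_i)g_i\|\;,\qquad\kappa_i=\|[h,\overline G]g_i\|\;,\qquad i\in O\;.
$$
By the definition of $\Ee$ and by \eqref{eq-Bessel}, $\|s\|\lesssim b$ and $\|\kappa\|\lesssim b$, and also $\kappa_i\lesssim b$.

\vspace{.1cm}

\noindent{\it Step 1: regularity of $h$.} For neighbors $i,k$ one has $2d\,G^0_{ik}=1+zm$. As $E\neq0$, it follows that $|\Im G_{ik}|\gtrsim1$ for neighbors in $O$. By \eqref{eq-Ward},
$$
(h_i-h_k)\Im G_{ik}=\langle(h_i-h)g_i,g_k\rangle+\langle g_i,(h-h_k)g_k\rangle\;,
$$
so that $|h_i-h_k|\lesssim s_i+s_k$. For $i\in N$ let $\tilde s_i=\|(h-h_u)g_i\|+|h_i-h_u|$, where $u$ is the announced site in (M2) and any site of $N$ otherwise. Always $\tilde s_i\lesssim b^2$. In (M2), Proposition~\ref{prop-geo} and \eqref{eq-negl} give
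\begin{equation}\label{eq-stilde}
\tilde s_u=s_u\;,\qquad\tilde s_i\lesssim\sum_{k\in U_u}s_k\;,\qquad\Sum\,\theta(\tilde s)^2\lesssim b^2\;.
\end{equation}

\noindent{\it Step 2: variation of the form.} Call $\varphi$ admissible if $\Ee(\varphi)\leq1$ and $|\varphi|\lesssim b$ on $N$. For instance, $h/b$ is admissible. Writing $\varphi=(\varphi-P\varphi)+P\varphi$ and using \eqref{eq-facts}, one finds $\|\varphi g_i\|\lesssim1$ for all $i\in O$. For $i\in C_N$ the open sites within distance $R$ of $i$ lie in $N$, so that even $\|\varphi g_i\|\lesssim b$. Consequently
\begin{equation}\label{eq-adm}
\sum_{i,k}\|\varphi g_i\|\,|\Tt_{ik}|\,X_k\lesssim b\,\theta(X)\;,\qquad\|[\varphi,D]\|_\HS\lesssim b\;.
\end{equation}
One obtains $\Ee'$ from $\Ee$ by replacing $G$ with $G-D$ and then deleting the edges at $N\subset O$. The deleted edges carry an energy of $\varphi$ of at most $\sum_{i\in N}\Gamma_i\|(\varphi-\varphi_i)g_i'\|^2\lesssim\pi_N$.

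Given a nonzero function on $O\setminus N$, extend it to $N$ by minimizing $\Ee$ and normalize it to $\Ee(\varphi)=1$. Then $\varphi=P\varphi$ on $N$, so $\varphi$ is admissible, and the above shows $\Ee'(\varphi)\geq\frac12$. Since $\nu_x=\Ee(h,\cdot)$, we conclude that
\begin{equation}\label{eq-Theta}
|J'(h)-J(h)|\lesssim b\,\Theta\;,\qquad\|\nu_x'-\Ee'(h,\cdot)\|_{*'}\lesssim\Theta\;,
\end{equation}
where $\Theta$ is the supremum of $|(\nu_x'-\nu_x)(\varphi)|+|(\Ee'-\Ee)(h,\varphi)|$ over admissible $\varphi$.

In $(\Ee'-\Ee)(h,\varphi)$ the part linear in $D$ is $-\Re\langle[h,G],[\varphi,D]\rangle_\HS$. It is $\Oo(b\,\theta(\kappa))$ by \eqref{eq-adm}. As $\|[h,D]\|_\HS\lesssim\theta(\tilde s)$, the quadratic part is $\Oo(b\,\theta(\tilde s))$. The deleted edges contribute $\Oo(\pi_N\max_N\tilde s)$. Hence
\begin{equation}\label{eq-varE}
|(\Ee'-\Ee)(h,\varphi)|\lesssim b\,\theta(\kappa+\tilde s)\;.
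\end{equation}

\noindent{\it Step 3: variation of the source.} For $y\in O$ let $D_y=g_y-g_y'$ and $\delta\mu_y=\mu_y'-\mu_y$. Then
\begin{equation}\label{eq-dmu}
\delta\mu_y(f)=-2\Re\langle g_y,fD_y\rangle+\langle D_y,fD_y\rangle-\sum_{i\in N}\Gamma_iT_{yi}'f_i\;.
\end{equation}
Here $\|D_y\|\lesssim\vartheta_y$ and $\sum_{i\in N}\Gamma_iT_{yi}'\lesssim b^2\theta(T_{y\,\cdot})$, and $\|\varphi D_y\|\lesssim b\,\vartheta_y$ for admissible $\varphi$. Thus the last two terms of \eqref{eq-dmu} are $\Oo(\|f\|_\infty\theta(T_{y\,\cdot}))$ for bounded $f$, and $\Oo(b\,\theta(T_{y\,\cdot}))$ for admissible $f$. With $\psi_y=\mu_y(\varphi)$ and $\chi_y=\delta\mu_y(\varphi)$,
\begin{equation}\label{eq-product}
(\nu_x'-\nu_x)(\varphi)=\delta\mu_x(\psi)+\mu_x(\chi)+\delta\mu_x(\chi)\;.
\end{equation}
We estimate the three terms for admissible $\varphi$ and $x\notin N$.

First, $|\psi|\lesssim b$. Let $F_k=\|\sum_{y\in O}G_{ky}\Gamma_y\overline{G_{xy}}\mu_y\|_*$, with the complexified norm. This bounds $|\langle g_x,\psi g_k\rangle|$. Clearly $F_k\lesssim b$. As $G$ is also a contraction on Hilbert space valued functions, $\|F\|^2\leq\sum_y\Gamma_yT_{xy}\|\mu_y\|_*^2\lesssim b^2$. By \eqref{eq-off}, $|\delta\mu_x(\psi)|\lesssim b\,\theta(F+T_{x\,\cdot})$.

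Second, let $\widetilde F_k=(\sum_{y\in O}\Gamma_yT_{xy}^2T_{yk})^{1/2}$. Then $\widetilde F_k\lesssim b$ and $\|\widetilde F\|\lesssim b$, because $q_x\lesssim b^2$. Moreover $T^{(2)}_{xk}\lesssim\widetilde F_k$, and by \eqref{eq-Bessel}
$$
\Bigl|\sum_{y\in O}\Gamma_yT_{xy}G_{yk}\langle g_y,\varphi g_i\rangle\Bigr|\leq\widetilde F_k\,\|\varphi g_i\|\;.
$$
Together with \eqref{eq-adm}, this gives $|\mu_x(\chi)|\lesssim b\,\theta(\widetilde F)$.

Third, $|\chi_y|\lesssim b\,\vartheta_y$, which is $\Oo(b^2)$ off $N$ and $\Oo(b)$ on $N$. As $\delta\mu_x(\one_N\chi)=-\mu_x(\one_N\chi)$, we get $|\delta\mu_x(\chi)|\lesssim b^2\vartheta_x$.

These three bounds and \eqref{eq-varE} show
$$
\Theta\lesssim b\,\theta\bigl(\kappa+\tilde s+F+\widetilde F+T_{x\,\cdot}+b\,|G_{x\,\cdot}|\bigr)\;.
$$
Hence $\Theta\lesssim b^2$, and $\Sum\,\one_{x\notin N}\Theta^2\lesssim b^4$ by \eqref{eq-theta} and \eqref{eq-stilde}. In view of \eqref{eq-square} and \eqref{eq-Theta}, the first two claims follow.

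\vspace{.1cm}

\noindent{\it Step 4: the drift.} Moves (M2) with $x\in N$ have total rate $\Oo(r^{-\alpha}R^d)$ and change $J(h)$ by $\Oo(1)$. By \eqref{eq-square} it thus remains to prove $\Gen J(h)\leq Cb^3$ with $h$ held fixed. For a fixed bounded $f$ and $y\in O$,
\begin{equation}\label{eq-driftmu}
\Gen\mu_y(f)=\sum_u\Gamma_uT_{yu}(Pf-f)_u+\Oo(b\|f\|_\infty)\;.
\end{equation}
Indeed, the terms linear in the change of $G$ add up to $-2\Re\sum\overline\Tt_{ik}G_{yi}\langle g_y,fg_k\rangle$, which is $\Oo(b\|f\|_\infty)$ by \eqref{eq-meanbound} and \eqref{eq-Bessel}. In the quadratic term of \eqref{eq-dmu}, by \eqref{eq-negl}, one may replace $D_y$ by $t(w_u,G_{uu})G_{yu}g_u$. Then \eqref{eq-optical} produces the term with $Pf$. The decay of $\Gamma_u$ produces the term with $-f$. The last term of \eqref{eq-dmu} contributes $\Oo(b^2\|f\|_\infty)$.

Now let $\psi_y=\mu_y(h)$ and $\chi_y=\delta\mu_y(h)$. As in \eqref{eq-product},
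$$
\Gen\nu_x(h)=(\Gen\mu_x)(\psi)+\mu_x\bigl(\Gen\mu_\cdot(h)\bigr)+\Sum\,\delta\mu_x(\chi)\;.
$$
One has $\psi=(\Im m)Ph+\Oo(b^3)$, and $P(Ph-h)\leq0$ by \eqref{eq-h}. So \eqref{eq-driftmu} bounds the first term from above by $Cb^3$. By \eqref{eq-driftmu} and \eqref{eq-h}, the second equals $-\Xi+\Oo(b^3)$, where
$$
\Xi=\sum_u\frac{\Gamma_u}{I_u}\bigl(T^{(2)}_{xu}\bigr)^2\geq0\;.
$$
For the third, \eqref{eq-dmu} and \eqref{eq-off} give $|\chi_y|\lesssim\theta(X^y)$ for $y\notin N$, where $X^y_k=b\,|\langle g_y,hg_k\rangle|+b^2T_{yk}$ satisfies $\|X^y\|\lesssim b^3$. Therefore $\chi^0=\one_{O\setminus N}\chi$ satisfies $\|\chi^0\|_\infty\lesssim b^3$ and $\Sum\|\chi^0g_x\|^2\lesssim b^6$. On $N$ one has $|\chi|\lesssim b^2$. Hence
$$
\Sum|\delta\mu_x(\chi)|\lesssim\Sum\bigl(\vartheta_x\|\chi^0g_x\|+b^3\theta(T_{x\,\cdot})\bigr)\lesssim b^3\;.
$$
This proves $\Gen\nu_x(h)\leq-\Xi+Cb^3$.

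Finally consider $\Gen\Ee(h)$. For $i,k\in N$, with $g_i\otimes g_k$ denoting the kernel $G_{ai}G_{ka'}$,
$$
|\langle[h,G],[h,g_i\otimes g_k]\rangle_\HS|\leq\tilde s_i\kappa_k+\tilde s_k\kappa_i\;.
$$
By \eqref{eq-mean}, \eqref{eq-stilde} and \eqref{eq-negl}, the linear terms are thus $\Oo(b\,\|s\|\,\|\kappa\|)=\Oo(b^3)$. Next, \eqref{eq-h} gives
$$
\tfrac12\|[h,g_u\otimes g_u]\|_\HS^2=I_us_u^2-\bigl(\mu_u(h)-I_uh_u\bigr)^2=I_us_u^2-\bigl(T^{(2)}_{xu}\bigr)^2\;.
$$
By \eqref{eq-optical} and \eqref{eq-stilde}, the quadratic terms therefore add up to $\sum_u\Gamma_us_u^2-\Xi+\Oo(b^3)$. The decay of $\Gamma_u$ contributes $-\sum_u\Gamma_us_u^2+\Oo(b^3)$. The deleted edges contribute $\Oo(\Sum\,\pi_N\max_N\tilde s^2)=\Oo(b^3)$. Thus $\Gen\Ee(h)=-\Xi+\Oo(b^3)$, and $\Gen J(h)\leq-\Xi+Cb^3\leq Cb^3$. \Qed

\section{Absolutely continuous spectrum}

\begin{theo}\label{theo-ac}
Let $d\geq2$, $0<\alpha<1$ and $\lambda>0$. Let $\rho\neq\delta_0$ be a probability measure on $\RM\cup\{\infty\}$ whose support is a compact subset of $\RM$ or is countable. Then, almost surely, the absolutely continuous spectrum of the operator \eqref{eq-H} has infinite multiplicity at Lebesgue almost every energy in $[-2d,2d]$.
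\end{theo}

The theorem will follow from an estimate at fixed energy that is uniform in $\eta$.

\begin{lemma}\label{lem-main}
Let $E$ be regular and $\Lambda$ finite. There are numbers $\epsilon(r_0)$ tending to $0$ as $r_0\to\infty$ such that for each $0<\eta\leq\eta_0$, with probability at least $1-\epsilon(r_0)$,
$$
\bigl|(\widetilde H-z)^{-1}_{xy}-G^0_{xy}\bigr|\leq\epsilon(r_0)\qquad\mbox{for all }x,y\in\Lambda\;.
$$
\end{lemma}

\Proof By Propositions~\ref{prop-net} and \ref{prop-remote}, (H) holds at time zero. Stop the process when it is aborted or when (H) first fails, the move causing the failure being included.

A site is followed from the time it becomes active, when it is still remote, until it is closed. This covers at most two stages, hence a time $\Oo(\log r)$. An entry $G_{xy}$ is followed from the time when both sites belong to $\Aa\cup\Lambda$. The entries within $\Lambda$ are followed stage by stage. If a move (M2) closes $x$ or $y$, the jump of $G_{xy}$ is replaced by zero. This changes its drift by $\Oo(r^{-\alpha}R^d)$ only.

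We use Freedman's inequality in Tropp's matrix version \cite{Fre,Tro}. Let $M$ be a martingale of matrices of size at most $n\times n$, with $M_0=0$ and jumps of norm at most $\sigma$. Let $\langle M\rangle$ be the larger of the norms of its two predictable quadratic variations. Then the probability that $\|M_t\|\geq a$ and $\langle M\rangle_t\leq v$ for some $t$ is at most $2n\exp(-a^2/(2v+2\sigma a/3))$. This passes to continuous time by discretization, since our jump rates are bounded in each stage. Put $L=\log^2r$ and let $v$ run through dyadic multiples of $\sigma^2$. Each stage involves only a power of $r$ of the martingales below. So, outside an event whose probability tends to $0$ as $r_0\to\infty$, all of them satisfy
$$
\|M_t\|\leq L\bigl(\langle M\rangle_t^{1/2}+\sigma\bigr)
$$
up to the stopping time. We exclude this event as well as abortion, and show that (H) holds with a margin.

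{\it The resistance.} When $x$ becomes active, $Z_x\lesssim b^8$. Proposition~\ref{prop-Z} then gives $Z_x\lesssim L^Cb^3$.

{\it The matrix $Q$.} Follow the block with rows in $A_k$ and columns in $A_{k-1}\cup A_k$ from the time when $A_k$ becomes active. Its initial norm is $\Oo(b^4)$. Closing sites only compresses it. The decay of $\Gamma$ multiplies earlier increments on both sides by deterministic diagonal contractions with bounded time derivative. After an integration by parts in the martingale term, Proposition~\ref{prop-G}(ii) therefore bounds the block by $L^Cb$. As $Q$ is symmetric, $\|\one_\Aa Q\one_\Aa\|\lesssim L^Cb$.

{\it The fourth moments.} Put $d_{xy}=\tau_2\sum_up_ue_uG_{xu}G_{uy}$. For $x\in\Aa\cup\Lambda$ and $y\in\Aa$, Proposition~\ref{prop-G}(i) gives
\begin{equation}\label{eq-entry}
\Bigl|G_{xy}-G^0_{xy}-\int d_{xy}\,ds\Bigr|\;\lesssim\;L\Bigl(\int T^{(2)}_{xy}\,ds\Bigr)^{1/2}+L^Cb^2\;,
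\end{equation}
where the integrals run over the time during which the entry has been followed. By \eqref{eq-facts} and \eqref{eq-Bessel}, $|d_{xy}|\lesssim b$ and $\sum_y\Gamma_y|d_{xy}|^2\lesssim b^2$, so that $\sum_y\Gamma_y|d_{xy}|^4\lesssim b^4$.

Let $x\in\Aa$. In $q_x=\sum_y\Gamma_y|G_{xy}|^4$, the sites within distance $R$ of $x$ are negligible. The sites with $|G_{xy}|\leq L^Cb^2$ contribute at most $L^{2C}b^4I_x$, and they include all other sites that are not active. For the rest we use \eqref{eq-entry}, Minkowski's inequality and the fact that $\Gamma_y$ decreases in time. With Proposition~\ref{prop-net},
$$
q_x\lesssim L^C\bigl(b^4+\sup_sZ_x(s)\bigr)\lesssim L^Cb^3\;.
$$
As $T^{(2)}_{xy}\leq(q_xq_y)^{1/2}$, the right side of \eqref{eq-entry} is now $\Oo(L^Cb^{5/4})$, also for $x\in\Lambda$.

{\it The entries.} For $x=y$, \eqref{eq-entry} becomes a linear integral equation:
$$
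e_x(t)=\Oo(L^Cb^{5/4})+\tau_2\int^t\sum_up_u(s)\,G_{xu}(s)^2\,e_u(s)\,ds\;.
$$
The matrix $(p_uG_{xu}^2)$, with $x\in\Aa$ and $u\in O\cap A_j$, has norm $\Oo(1)$ on $\ell^\infty$ by \eqref{eq-Ward}. It has norm $\Oo(b^{1/2})$ on $\ell^2$ by (H3), because $p_u\lesssim p_x$. Iterate the equation $k$ times, with $k$ fixed. This reaches back at most $k+1$ stages, over which $r$ and $b$ change by constant factors. Estimate the first $k$ terms in $\ell^\infty$ and the remainder in $\ell^2$. The remainder is $\Oo(r^{d/2}L^kb^{k/2})$, which is at most $b^2$ for large $k$. Thus $|e_x|\lesssim L^Cb^{5/4}$, and \eqref{eq-entry} gives $|G_{xy}-G^0_{xy}|\lesssim L^Cb^{5/4}$ for $x\in\Aa\cup\Lambda$, $y\in\Aa$. For $x,y\in\Lambda$, Proposition~\ref{prop-G}(i) shows that $G_{xy}$ changes by $\Oo(L^Cb)$ in each stage. The sum over all stages is $\Oo(r_0^{-\beta/2})$.

For large $r_0$, all bounds of (H) have been improved by a power of $b$, or of $r_0$ for the entries within $\Lambda$. When a new stage begins, $b$ changes by a constant factor, and Proposition~\ref{prop-remote} covers the new active shell. Hence (H) never fails. After stage $j$, the potential $W$ agrees with that of $\widetilde H$ on $|x|_\infty<2^{j+1}$. As $\eta>0$, the entries $G_{xy}$ converge to those of $(\widetilde H-z)^{-1}$. \Qed

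\noindent{\bf Proof of Theorem~\ref{theo-ac}.} Let $\Lambda$ consist of $n$ sites on the first coordinate axis. For regular $E$, the restriction of $\Im(\Delta-E-\imath0)^{-1}$ to $\Lambda$ is positive definite, because a nonzero trigonometric polynomial in $k_1$ alone cannot vanish on the Fermi surface. Apply Lemma~\ref{lem-main} along a sequence $\eta\to0$. With probability at least $1-\epsilon(r_0)$, its conclusion holds for infinitely many $\eta$ of this sequence. For large $r_0$, the boundary value of $\Im(\widetilde H-z)^{-1}$ on $\Lambda$ then has rank $n$ whenever it exists.

For each configuration this boundary value exists at almost every $E$, and its rank is at most the absolutely continuous multiplicity of $\widetilde H$. The resolvents of $H$ and $\widetilde H$, extended by zero to deleted sites, differ by an operator of finite rank. By the Kato--Birman theorem their absolutely continuous parts are unitarily equivalent. Let $r_0\to\infty$. Fubini's theorem shows that almost surely the multiplicity for $H$ is at least $n$ at almost every $E\in[-2d,2d]$. As $n$ is arbitrary, the proof is complete. \Qed

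\section*{Appendix A: Green function of the Laplacian}

Let $\omega(k)=2\sum_i\cos k_i$ and $G^\zeta(x)=(\Delta-\zeta)^{-1}_{x0}$. For $\xi\in\TM^d$, $|\xi|$ denotes the distance to $0$.

\begin{lemma}\label{lem-free}
Let $E\in(-2d,2d)\setminus2\ZM$. For $\zeta,\zeta'$ near $E$ in the upper half-plane and $v=\Im\zeta$, the following holds with some $0<c<1$.

\noindent{\rm(i)} $\Im G^\zeta(0)\asymp1$, $\;|G^\zeta(x)-G^{\zeta'}(x)|\lesssim|\zeta-\zeta'|^c$ and $|G^\zeta(x)|\lesssim\min\{(1+|x|)^{-c},v^{-1}e^{-cv|x|}\}$.

\noindent{\rm(ii)} $v\,\bigl|\sum_x|G^\zeta(x)|^2e^{\imath\xi\cdot x}\bigr|\lesssim(v/|\xi|)^c$.

\noindent{\rm(iii)} $\bigl|\sum_xG^\zeta(x)^2e^{\imath\xi\cdot x}\bigr|\lesssim v^{c-1}$.
\end{lemma}

\Proof The Fermi surface $\{\omega=E\}$ is a compact analytic hypersurface. We claim that for $\xi\neq0$ there is no open piece of it on which $\xi\cdot k$ is constant, or on which $\xi\cdot\nabla\omega$ or $\omega(\cdot+\xi)-\omega$ vanishes. For $d=2$ this holds because the surface is a strictly convex closed curve. Let $d\geq3$, and suppose that $\sum_if_i(k_i)$ is constant on an open piece. Near a point where no $\sin k_i$ vanishes, the ratios $f_i'(k_i)/\sin k_i$ all agree. They are constant since any two coordinates can be varied independently. This rules out the first two functions. For the third it forces $\xi=(\pi,\ldots,\pi)$, and then the function equals $-2E\neq0$.

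By analyticity and compactness, the orders of vanishing are bounded uniformly. Here the family $(\omega(\cdot+\xi)-\omega)/|\xi|$ is compactified by the directional derivatives of $\omega$. Van der Corput's estimates \cite[Ch.~VIII]{Ste} thus give two bounds for the measures $\sigma_{E'}=\delta(\omega-E')\,dk$, uniformly for $E'$ near $E$:
$$
|\hat\sigma_{E'}(x)|\lesssim(1+|x|)^{-c}\;,\qquad\sigma_{E'}\bigl\{|\omega(\cdot+\xi)-\omega|\leq s\bigr\}\lesssim(s/|\xi|)^c\;.
$$

(i) As $|\partial_{E'}\hat\sigma_{E'}(x)|\lesssim1+|x|$, some H\"older norm of $E'\mapsto\hat\sigma_{E'}(x)$ near $E$ decays as a power of $|x|$. By Privalov's theorem, so does that of its Cauchy integral with a smooth cutoff. The energies away from $E$ contribute the Fourier coefficients of a smooth function. The density of states at $E$ is positive, and the exponential bound is the Combes--Thomas estimate.

(ii) The sums in (ii) and (iii) are both bounded by $\int|\omega(k)-\zeta|^{-1}|\omega(k+\xi)-\zeta|^{-1}dk$. Let $s=(v|\xi|)^{1/2}$. By the Cauchy--Schwarz inequality, the region where $\omega(k)$ or $\omega(k+\xi)$ is at distance more than $s$ from $\Re\zeta$ contributes $\Oo(v^{-1}(v/s)^{1/2})$. On the rest, $|\omega(k+\xi)-\omega(k)|\leq2s$, so it contributes $\Oo(v^{-1}(s/|\xi|)^{c/2})$.

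(iii) The last argument covers $|\xi|\geq\xi_0$ for any fixed $\xi_0>0$. For $|\xi|<\xi_0$ put $\omega_s=(1-s)\omega+s\,\omega(\cdot+\xi)$. The sum equals $(2\pi)^{-d}\int_0^1ds\int(\omega_s(k)-\zeta)^{-2}dk$. For small $\xi_0$ the functions $\omega_s$ have no critical value near $E$. Their densities of states are then uniformly smooth there, and the integral is $\Oo(1)$. \Qed

\section*{Appendix B: $T$-matrices of finite clusters}

Let $X\subset\ZM^d$ be finite and let the strengths $w_x=\tan\phi_x\in\Ww$, $x\in X$, be given. We view $\phi$ as a diagonal matrix. If the resolvent restricted to $X$ is $B$, the $T$-matrix for adding these impurities is
$$
\Tt^1=\sin\phi\,(\cos\phi+B\sin\phi)^{-1}\;.
$$
This formula includes the values $w_x=0$ and $w_x=\infty$.

\begin{lemma}\label{lem-cluster}
Let $E$ be regular and $K$ fixed. There are $c,C>0$ such that $\|\Tt^1\|\leq C$ whenever $|X|\leq K$ and the entries of $B$ differ by at most $c$ from those of $B^0=(G^{E+\imath0}(x-y))_{x,y\in X}$.
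\end{lemma}

\Proof We first show that $\cos\phi+B^0\sin\phi$ is invertible. Let $a$ be in its kernel and $f=(\sin\phi)a$. Then $f^*B^0f=-a^*(\sin\phi\cos\phi)a$ is real. So $\hat f$ vanishes on the Fermi surface, $\hat f/(\omega-E)$ is smooth, and $\psi=G^{E+\imath0}*f$ is square summable. One has $(\Delta-E)\psi=f$, and $\psi=-(\cos\phi)a$ on $X$. Hence $\psi$ vanishes on the deleted sites and solves the eigenvalue equation at energy $E$ for the operator with these finitely many impurities. As $E$ is regular, $\psi=0$. Then $f=0$ and $a=0$.

Now consider any sequence of clusters with at most $K$ sites. Along a subsequence, they split into translates of fixed clusters whose mutual distances tend to infinity, and the angles converge to angles of strengths in $\Ww$. By Lemma~\ref{lem-free}(i), the matrices $\cos\phi+B^0\sin\phi$ converge to a direct sum of invertible matrices. So their inverses are bounded uniformly, and this bound survives a small perturbation of $B^0$. \Qed

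\end{document}
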